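\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\head}[2]{\begin{center}\textbf{#1. #2}\end{center}\setcounter{section}{#1}\setcounter{equation}{0}}

\begin{document}

\begin{center}
\begin{large}
\textbf{Smooth Local Solutions of the Monge-Amp\`ere Equation at Second Order Zeros in Every Dimension}
\end{large}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider the local problem of prescribing the Gauss-Kronecker curvature $K$ of a graph over $\mathbb{R}^n$ near a point where $K$ vanishes. We prove that a $C^\infty$ solution exists if the Hessian of $K$ has a negative eigenvalue and, for odd $n$, whenever $K$ does not vanish to third order. Nothing is assumed about the zero set of $K$. As a consequence every Morse function, in every dimension, is locally the curvature of a smooth graph.
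\end{abstract}

\head{1}{Introduction}

Which functions occur as the Gauss-Kronecker curvature of a small piece of smooth hypersurface? For graphs over $\mathbb{R}^n$ this asks for local solutions of
\begin{equation}\label{ma}
\det D^2u=K(x)f(x,u,Du)
\end{equation}
with $f=(1+|Du|^2)^{(n+2)/2}$. The answer is classical when $K(0)\neq0$ or when $K$ is analytic. Our aim is to treat, in all dimensions, the first case in which the zero set of $K$ can be singular, namely that of a second order zero.

Most of what is known concerns the plane. Lin obtained solutions of arbitrarily high finite regularity when $K\geq0$ [9], and when $K$ has a simple zero [10]. Khuri [7] did the same at a nondegenerate critical point. Han and Khuri [4] found $C^\infty$ solutions when the type changes, to finite order, across two transverse curves. For $K\leq0$ see Han, Hong, and Lin [3] and Chen [1]. There are also smooth planar Monge-Amp\`ere equations with no local solution. Examples were given by Khuri [8] and, for the equation of isometric embedding, by OpenAI [14] and Luo and Wang [12].

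In higher dimensions, Hong and Zuily [5] proved that (\ref{ma}) has a $C^\infty$ local solution if $K\geq0$, $K$ does not vanish to infinite order, and $K^{-1}(0)$ lies in finitely many $C^1$ hypersurfaces. Han [2] constructed solutions of finite regularity for a class of equations which change type across one smooth hypersurface. For $n\geq3$ we know of no existence theorem, even in finite regularity, which applies to a general smooth $K$ with a saddle point on its zero set. We prove the following.\medskip

\textbf{Theorem 1.1.} \textit{Let $n\geq2$. Let $K$ be smooth near the origin of $\mathbb{R}^n$ with $K(0)=0$, and let $f$ be smooth and positive near the origin of $\mathbb{R}^n\times\mathbb{R}\times\mathbb{R}^n$. Assume one of the following:}

$i)$ \textit{$DK(0)\neq0$;}

$ii)$ \textit{$D^2K(0)$ has a negative eigenvalue;}

$iii)$ \textit{$n$ is odd and $D^2K(0)\neq0$.}

\noindent\textit{Then (\ref{ma}) has a $C^\infty$ solution in a neighborhood of the origin.}\medskip

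\textbf{Corollary 1.1.} \textit{Near each point of its domain, a Morse function of $n$ variables is the Gauss-Kronecker curvature of a $C^\infty$ graph in $\mathbb{R}^{n+1}$. If $n$ is odd, the same holds for any smooth function at any point where its $2$-jet is not zero.}\medskip

\textbf{Remark 1.1.} \textit{The theorem applies to $K=-x_n^2+\mu(x_1,\ldots,x_{n-1})$ for every smooth $\mu$ with $\mu(0)=0$, so the set $\{K>0\}$ may have infinitely many components. It does not cover zeros of order three or more, nor critical zeros with $D^2K(0)\geq0$ when $n$ is even. Whether (\ref{ma}) is locally solvable for every smooth $K$ when $n\geq3$ is not decided here.}\medskip

After a Legendre transform and a rescaling, the linearized equation at a second order zero is a small perturbation of
\begin{equation}\label{model}
w_{tt}+(\mu(y)-t^2)\Delta_yw=\varphi,
\end{equation}
where $\mu$ is small but otherwise arbitrary. The elliptic region $t^2<\mu$ has an edge along $t=\mu=0$, and the difficulty lies there. Differentiating (\ref{model}) $m$ times produces first order terms of size $m|\nabla\mu|$, which do not vanish on the edge. On a fixed domain the usual energy estimates absorb them for only finitely many $m$.

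We therefore solve the linear equation only approximately, for data of frequency $N$. Within distance about $1/N$ of the edge a finite power series suffices. The rest of the domain is divided into dyadic shells. On the strictly hyperbolic part of each shell we use an energy estimate with a power weight, in the spirit of Oleinik [13]. On the part where the type changes we use a Carleman estimate, proved by the standard commutator method [6]. The second estimate needs a very large parameter, but its weight is bounded, so it costs no derivatives. As a result the number of derivatives lost at order $m$ is a small fraction of $m$. It has been known since {\L}ojasiewicz and Zehnder [11] that a Nash-Moser scheme can tolerate such a loss. Since our approximate inverse depends on $m$, we give the iteration in full.

In $\S2$ the equation is brought to a canonical form. The weighted estimates are proved in $\S3$, and they are used in $\S4$ to solve the linear problem. The iteration and the proofs of Theorem 1.1 and Corollary 1.1 occupy $\S5$.

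\head{2}{The Canonical Form}

Let $\Omega=(-1,1)\times(\mathbb{R}/2\pi\mathbb{Z})^{n-1}$, with coordinates $(t,y)$. The symbols $\nabla$ and $\Delta$ refer to $y$ alone, while $D=(\partial_t,\nabla)$. All functions are real, and $\|\cdot\|$ and $(\cdot,\cdot)$ are the norm and inner product of $L^2(\Omega)$. Elements of $C_c^\infty(\Omega)$ are periodic in $y$ and vanish near $t=\pm1$.

Our first step is a Legendre transform in $n-1$ of the variables (compare [15]).\medskip

\textbf{Lemma 2.1.} \textit{Under the hypotheses of Theorem 1.1 there are $\kappa\in\{1,2\}$ and a function $h(\varepsilon,t,y,z,q)$, smooth for small $\varepsilon\geq0$, $(t,y)\in\overline\Omega$, and $|z|+|q|\leq2$, with the following property. Set}
\begin{equation}\label{Phi}
\Phi(v)=v_{tt}+\big(-t^\kappa+\varepsilon h(\varepsilon,t,y,v,Dv)\big)\det(I+\nabla^2v),\qquad
v_0=\frac{t^{\kappa+2}}{(\kappa+1)(\kappa+2)}.
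\end{equation}
\textit{If $\varepsilon>0$ is small, and $\Phi(v)=0$ has a solution $v\in C^\infty(\overline\Omega)$ with $\|v-v_0\|_{C^2}$ small, then (\ref{ma}) has a smooth solution near the origin.}\medskip

\textit{Proof.} Let $\kappa=1$ if $DK(0)\neq0$, and $\kappa=2$ otherwise. When $n$ is odd, replacing $u$ by $-u$ replaces $K$ by $-K$. So if $\kappa=2$ we may assume $(ii)$. A linear change of the variables $x=(x',x_n)$ preserves the form of (\ref{ma}), and allows us to assume that
\[
f(0)\,\partial_{x_n}^\kappa K(0)=-\kappa!.
\]

Let $U(\xi,x_n)$ be a function with $D_\xi^2U>0$, and define $u$ by $x'=D_\xi U$, $u=\xi\cdot x'-U$. Then
\[
Du=(\xi,-U_{x_n}),\qquad \det D^2u=-U_{x_nx_n}/\det D^2_\xi U.
\]
Hence (\ref{ma}) becomes $U_{x_nx_n}+Kf\det D_\xi^2U=0$. Now put
\[
x_n=\varepsilon^2t,\qquad \xi=\varepsilon^{\kappa+2}y,\qquad U=\varepsilon^{2\kappa+4}\big(\tfrac12|y|^2+v(t,y)\big).
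\]
We have $x'=\varepsilon^{\kappa+2}(y+\nabla v)$, $U_{x_nx_n}=\varepsilon^{2\kappa}v_{tt}$, and $D_\xi^2U=I+\nabla^2v$. By Taylor's formula $\varepsilon^{-2\kappa}Kf$ is a smooth function of $(\varepsilon,t,y,v,Dv)$, equal to $-t^\kappa$ at $\varepsilon=0$. This gives (\ref{Phi}).

Multiply $h$ by a cut-off function of $y$ which equals $1$ for $|y|\leq1$ and vanishes for $|y|\geq2$, and extend it periodically. If $v$ is $C^2$ close to $v_0$, then $y\mapsto y+\nabla v(t,y)$ maps the unit ball diffeomorphically onto a domain containing the ball of radius $1/2$. Thus $u$ is defined and smooth near $x=0$. Q.E.D.\medskip

The linear operators that we shall study have the form
\begin{equation}\label{P}
P=Q+b\cdot\nabla+c,\qquad Q=\partial_t^2+\nabla\cdot A\nabla,\qquad A=ka,
\end{equation}
where $k$ is a function and $a$ is a symmetric matrix. The coefficients are smooth on $\overline\Omega$ and satisfy
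\begin{gather}
\|k+t^\kappa\|_{C^6}+\|a-I\|_{C^6}+\|b\|_{C^6}+\|c\|_{C^6}\leq\varepsilon_0,\label{H1}\\
\|k\|_{C^j}+\|a\|_{C^j}+\|b\|_{C^j}+\|c\|_{C^j}\leq B_jN^{j-2},\qquad j\geq2.\label{H2}
\end{gather}
Here $\varepsilon_0$ is a small number depending only on $n$, $\{B_j\}$ is a given sequence, and $N\geq1$ is a frequency parameter.\medskip

\textbf{Lemma 2.2.} \textit{For each $\varepsilon_0>0$ there is $\varepsilon_1>0$ such that the following holds. Suppose that $\varepsilon\leq\varepsilon_1$ and}
\begin{equation}\label{adm}
\|v-v_0\|_{C^{10}}\leq\varepsilon_1,\qquad \|v\|_{C^j}\leq A_jN^{j-10}\quad(j\geq10).
\end{equation}
\textit{Then $\Phi'(v)=EPE^{-1}$, where $E$ is a positive function, $P$ satisfies (\ref{P})--(\ref{H2}), and}
\[
\|E^{\pm1}\|_{C^j}+\|\Phi(v)\|_{C^j}\leq B_jN^j,\qquad j\geq0.
\]
\textit{The $B_j$ depend only on $h$ and the constants $A_j$.}\medskip

\textit{Proof.} Let $k=-t^\kappa+\varepsilon h(\varepsilon,t,y,v,Dv)$, and let $a$ be the cofactor matrix of $I+\nabla^2v$. Then
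\[
\Phi'(v)=Q+b_0\partial_t+b_1\cdot\nabla+c_1,
\]
and conjugation by $E=\exp(-\frac12\int_0^tb_0\,dt)$ removes the term $b_0\partial_t$. The resulting coefficients involve at most four derivatives of $v$. At $\varepsilon=0$, $v=v_0$ they are $k=-t^\kappa$, $a=I$, $b=0$, $c=0$. So (\ref{H1}) follows by continuity. The remaining bounds follow from the chain rule. Q.E.D.

\head{3}{Weighted Estimates}

Only (\ref{H1}) is used in this section. Unless we say otherwise, $C$ and $c_0$ are positive constants depending only on $n$.

Suppose first that $\kappa=2$. For each $y$ the function $k(\cdot,y)$ has a unique critical point $t_0(y)$. Set
\[
s=t-t_0(y),\qquad \mu(y)=k(t_0(y),y).
\]
The implicit function theorem and Taylor's formula give
\begin{equation}\label{k}
k=\mu-s^2(1+\vartheta),\qquad \|t_0\|_{C^5}+\|\mu\|_{C^5}+\|\vartheta\|_{C^4}\leq C\varepsilon_0.
\end{equation}
We measure position relative to the edge $s=\mu=0$ by
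\[
\rho=(s^4+\mu^2)^{1/2}\leq2,\qquad z=s^2/|\mu|\in[0,\infty].
\]

Given exponents $p_1\geq p$ and radii $0<\delta_0<\delta_1<1$, define the continuous nondecreasing function
\[
\gamma(\rho)=\begin{cases}\rho^p&\text{if }\rho\geq\delta_1,\\
\delta_1^p(\rho/\delta_1)^{p_1}&\text{if }\delta_0\leq\rho\leq\delta_1,\\
\gamma(\delta_0)&\text{if }\rho\leq\delta_0.\end{cases}
\]
Fix a smooth nondecreasing $\Psi\leq5$ with $\Psi(z)=z$ for $z\leq4$ and $\Psi$ constant for $z\geq5$. Fix also a smooth $\theta$, with values in $[0,1]$, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. Our weight is
\[
\omega=\gamma(\rho)\exp\big(T\theta(\rho/\delta_0)\Psi(z)\big),
\]
where $T$ is a large constant. It is Lipschitz, and
\begin{equation}\label{om}
\gamma(\rho)\leq\omega\leq e^{5T}\gamma(\rho),\qquad |\nabla\omega|\leq C(p_1+T)\delta_0^{-1}\omega.
\end{equation}
Finally we write
\[
\mathcal{N}u=\rho^{-1/2}|u_t|+|\nabla u|+\rho^{-1}|u|.
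\]

\textbf{Lemma 3.1.} \textit{Let $\kappa=2$. There are $p_0$ and $C_0$, depending only on $n$, with the following property when $\varepsilon_0$ is small. If $p_1\geq p\geq p_0$ and $T=T(p_1)$ is large enough, then}
\begin{equation}\label{carl}
p\,\|\omega\,\mathcal{N}u\|\leq C_0\|\omega Qu\|
\end{equation}
\textit{for all $u\in C_c^\infty(\Omega)$ which vanish where $\rho\leq\delta_0$.}\medskip

\textit{Proof.} Assume first that $u$ is supported in a shell $\delta\leq\rho\leq4\delta$, with $\delta\leq2$. Replace $t,y$ by $t/\sqrt\delta$, $y/\delta$, and replace $s,\mu,k,\rho$ by $s/\sqrt\delta$, $\mu/\delta$, $k/\delta$, $\rho/\delta$. We keep the old names. The operator $\delta Q$ takes the form (\ref{P}) again, and $\delta\,\mathcal{N}u$ becomes comparable to $|Du|+|u|$. We still have $s_t=1$ and $k=\mu-s^2(1+\vartheta)$. Moreover $\nabla s$, $\nabla\mu$, $\vartheta$, and $a-I$ are $O(\varepsilon_0)$ in $C^4$, uniformly in $\delta$. On the support of $u$ we have $1\leq\rho\leq4$ and $\theta=1$. We distinguish two cases.\smallskip

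\textit{Case 1: $z\geq2$ on the support of $u$.} By symmetry we may assume that $s>0$ there. Then $s\geq c_0$ and $-A\geq c_0I$. Let $\lambda=\log\omega$. We have $\rho_t\geq c_0$ and $|\nabla\rho|\leq C\varepsilon_0$. Likewise $z_t\geq c_0$ and $|\nabla z|\leq C\varepsilon_0$ where $\Psi'(z)\neq0$. Since $\rho\gamma'/\gamma\geq p$ and $\Psi'\geq0$, it follows that
\[
\lambda_t\geq c_0p,\qquad |\nabla\lambda|\leq C\varepsilon_0\lambda_t.
\]
Integration by parts gives
\[
-2\int\omega^2u_tQu=\int\omega^2\Big[2\lambda_t(u_t^2-A\nabla u\cdot\nabla u)-A_t\nabla u\cdot\nabla u+4u_t\,A\nabla\lambda\cdot\nabla u\Big].
\]
If $\varepsilon_0$ is small and $p_0$ is large, the right side is at least $c_0p\|\omega Du\|^2$. Also $\int\omega^2\lambda_tu^2=-\int\omega^2uu_t$, so that $c_0p\|\omega u\|\leq\|\omega u_t\|$. This proves (\ref{carl}) in Case 1, for every $T\geq0$.\smallskip

\textit{Case 2: $z\leq4$ on the support of $u$.} Now $\nu=|\mu|$ is comparable to $1$, $z=s^2/\nu$, and $\omega=\gamma(\rho)e^{Tz}$. Write $Q=\partial_\alpha G^{\alpha\beta}\partial_\beta$ with $G=\mathrm{diag}(1,A)$, and let $X=G^{\alpha\beta}z_\alpha\partial_\beta$. If $\zeta=e^{Tz}u$, then $e^{Tz}Qu=S\zeta+R\zeta$, where
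\[
S=Q+T^2Xz,\qquad R=-T(2X+Qz).
\]
Here $Xz$ and $Qz=\mathrm{div}\,X$ act by multiplication. The operator $S$ is symmetric and $R$ is skew-symmetric. Integrating by parts,
\begin{equation}\label{comm}
2(S\zeta,R\zeta)=\int 2T\big[2G^{\alpha\beta}(\partial_\beta X^\sigma)\zeta_\alpha\zeta_\sigma-(XG^{\alpha\beta})\zeta_\alpha\zeta_\beta\big]+\big[2T^3X(Xz)-TQ(Qz)\big]\zeta^2.
\end{equation}

The $t$-component of $X$ is $2s/\nu$. Each $y$-component is $s$ times a function which is $O(\varepsilon_0)$ in $C^1$. Also $A_t=-2sI+O(\varepsilon_0)$. Therefore the first bracket in (\ref{comm}) equals
\[
\frac4\nu\big(\zeta_t^2+s^2|\nabla\zeta|^2\big)+O(\varepsilon_0)|D\zeta|^2,
\]
while $X(Xz)=16s^2\nu^{-3}(1+O(\varepsilon_0))$ and $|Q(Qz)|\leq C$. If we set
\[
\mathcal{I}=\|S\zeta\|^2+T\|\zeta_t\|^2+T\|s\nabla\zeta\|^2+T^3\|s\zeta\|^2,
\]
we obtain
\begin{equation}\label{I}
c_0\mathcal{I}\leq\|e^{Tz}Qu\|^2+C\varepsilon_0T\|D\zeta\|^2+CT\|\zeta\|^2.
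\end{equation}

We next bound the last two terms by $\mathcal{I}$. The identity $\|\zeta\|^2=-2(s\zeta,\zeta_t)$ gives $T^2\|\zeta\|^2\leq\mathcal{I}$. From
\[
(S\zeta,k\zeta)=\int-k\zeta_t^2-k^2a\nabla\zeta\cdot\nabla\zeta+\big(\tfrac12Qk+T^2kXz\big)\zeta^2
\]
and $|Xz|\leq Cs^2$ we then find $T\|k\nabla\zeta\|^2\leq C\mathcal{I}$. Since $|\mu|\geq c_0$, we have $s^2+k^2\geq c_0$. Hence $T\|D\zeta\|^2\leq C\mathcal{I}$. For small $\varepsilon_0$ and large $T$, (\ref{I}) now yields $\mathcal{I}\leq C\|e^{Tz}Qu\|^2$.

As $e^{Tz}|Du|\leq|D\zeta|+CT|s\zeta|$, we conclude that
\[
\sqrt T\,\big\|e^{Tz}(|Du|+|u|)\big\|\leq C\|e^{Tz}Qu\|.
\]
The factor $\gamma(\rho)$ varies by at most $4^{p_1}$ on the shell. So (\ref{carl}) holds in Case 2 once $\sqrt T\geq4^{p_1}p_1$.\smallskip

For general $u$ we return to the original variables. Take a dyadic partition of unity in $\rho$, and multiply it by a partition in $z$ subordinate to $\{z>2\}$ and $\{z<4\}$. The resulting functions $\chi_i$ have supports of bounded overlap. In the rescaled variables their first two derivatives are bounded, so that $|[Q,\chi_i]u|\leq C\,\mathcal{N}u$. Apply the two cases to each $\chi_iu$, square, and sum. This gives
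\[
p\|\omega\,\mathcal{N}u\|\leq C\|\omega Qu\|+C\|\omega\,\mathcal{N}u\|.
\]
The last term is absorbed if $p_0$ is large. Q.E.D.\medskip

We now remove the condition on the support, and include the easier case $\kappa=1$. In that case we take $\omega=e^{Tt}$ with $T=p^2$. Let us write $|\zeta|_1=|\zeta|+|\nabla\zeta|$.\medskip

\textbf{Corollary 3.1.} \textit{With $p$, $p_1$, and $T$ as above, every $\zeta\in C_c^\infty(\Omega)$ satisfies}
\begin{equation}\label{carl2}
p\,\big\|\omega|\zeta|_1\big\|\leq C_1\|\omega Q\zeta\|+\eta\,\big\||\zeta|_1\big\|.
\end{equation}
\textit{Here $C_1$ depends only on $n$. If $\kappa=1$ then $\eta=0$. If $\kappa=2$ then $\eta=C'\delta_0^{-1}\gamma(\delta_0)$, where $C'$ depends only on $n$, $p_1$, and $T$.}\medskip

\textit{Proof.} Let $\kappa=2$. Apply Lemma 3.1 to $u=\chi(\rho/\delta_0)\zeta$, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. On $\{\rho\leq2\delta_0\}$ we have $\omega\leq2^{p_1}e^{5T}\gamma(\delta_0)$. So the commutator with $\chi$, and the part of the left side of (\ref{carl2}) which comes from this set, are at most
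\[
C'\gamma(\delta_0)\big(\delta_0^{-1/2}\|\zeta_t\|+\|\nabla\zeta\|+\delta_0^{-1}\|\zeta\|\big).
\]
To eliminate $\zeta_t$, use $\|\zeta_t\|^2\leq\|Q\zeta\|\|\zeta\|+C\|\nabla\zeta\|^2$. This gives
\[
C'\delta_0^{-1/2}\|\zeta_t\|\leq\|Q\zeta\|+C''\delta_0^{-1}\big\||\zeta|_1\big\|.
\]
Since $\gamma(\delta_0)\leq\omega$, (\ref{carl2}) follows after enlarging $C'$.

Let $\kappa=1$, and put $\psi=e^{Tt}\zeta$. Then $\omega Q\zeta=\psi_{tt}-2T\psi_t+T^2\psi+\nabla\cdot A\nabla\psi$. Therefore
\[
-2(\omega Q\zeta,\psi_t)=4T\|\psi_t\|^2-(A_t\nabla\psi,\nabla\psi)\geq4T\|\psi_t\|^2+\tfrac12\|\nabla\psi\|^2.
\]
It follows that $T\|\nabla\psi\|^2+4T^2\|\psi_t\|^2\leq\|\omega Q\zeta\|^2$. As $\|\psi\|\leq2\|\psi_t\|$, this implies (\ref{carl2}). Q.E.D.

\head{4}{Linear Theory}

From now on we set
\[
\delta_1=N^{-1.02},\qquad \delta_0=N^{-1.05},\qquad M=N^{1.1},\qquad L=1-M^{-2}\Delta.
\]
The goal of this section is the following approximate solvability theorem.\medskip

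\textbf{Theorem 4.1.} \textit{There are $\varepsilon_0>0$ and $r_0$, depending only on $n$, such that the following holds for each integer $r\geq r_0$. Suppose that $P$ satisfies (\ref{P})--(\ref{H2}), and that $\|\varphi\|_{C^j}\leq B_jN^j$ for all $j\geq0$. If $N$ is sufficiently large, depending only on $n$, $r$, and $\{B_j\}$, then there exists $w\in H^r(\Omega)$ with}
\[
\|Pw-\varphi\|\leq N^{-r},\qquad \|w\|_{H^j}\leq N^{r/1000}M^j\quad(0\leq j\leq r).
\]

We need three lemmas. The first shows that our weights are nearly constant at the scale of $L^{-1}$.\medskip

\textbf{Lemma 4.1.} \textit{If $\omega>0$ is Lipschitz and $|\nabla\omega|\leq c_0M\omega$, with $c_0=c_0(n)$ small, then}
\[
\|\omega\,\partial_y^\alpha L^{-j}g\|\leq C(n,j)M^{|\alpha|}\|\omega g\|,\qquad |\alpha|\leq2j.
\]

\textit{Proof.} By composition it suffices to take $j=1$. Let $u=L^{-1}g$. Then
\[
\int\omega^2gu\geq\int\omega^2\big(u^2+M^{-2}|\nabla u|^2-2c_0M^{-1}|u||\nabla u|\big),
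\]
which settles $|\alpha|\leq1$. For $|\alpha|=2$ use $\Delta u=M^2(u-g)$, together with the inequality
\[
\int\omega^2|\nabla^2u|^2\leq\int\omega^2(\Delta u)^2+CM\int\omega^2|\nabla u||\nabla^2u|,
\]
which is obtained by integrating by parts twice. Q.E.D.\medskip

The second lemma is an estimate for the formal adjoint $P^*$ in negative norms. Its main point is that $p$ grows only like $\varepsilon_0m$.\medskip

\textbf{Lemma 4.2.} \textit{There is $C_2=C_2(n)$ such that the following holds. Given an integer $m\geq1$, let}
\begin{equation}\label{p}
p=p_0+2C_1(C_2\varepsilon_0m+1).
\end{equation}
\textit{Fix any $p_1\geq p$, and let $\omega$ and $\eta$ be as in Corollary 3.1. Then for large $N$ and all $\sigma\in C_c^\infty(\Omega)$,}
\begin{equation}\label{dual}
\|\omega L^{-m}\sigma\|\leq C\|L^{-m}P^*\sigma\|+C\eta M\|L^{1-m}\sigma\|,
\end{equation}
\textit{where $C$ depends only on $n$, $m$, and $p_1$.}\medskip

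\textit{Proof.} By (\ref{om}), Lemma 4.1 applies to $\omega$ when $N$ is large, because $\delta_0M\to\infty$. Let $\zeta=L^{-m}\sigma\in C_c^\infty(\Omega)$, and write $\mathrm{ad}\,Z=[\Delta,Z]$. From $ZL=LZ+M^{-2}\mathrm{ad}\,Z$ we get
\[
L^{-m}P^*\sigma=\sum_{j=0}^m\binom mjM^{-2j}L^{-j}(\mathrm{ad}^jP^*)\zeta=:Q\zeta+\mathcal{E}\zeta.
\]
Here $P^*=Q-b\cdot\nabla+(c-\nabla\cdot b)$, and $\mathrm{ad}\,\partial_t^2=0$. If $g$ is a multiplication operator, then $\mathrm{ad}^jg$ is a linear combination of operators $\partial_y^\alpha\circ(\partial_y^\beta g)$ with $|\alpha|+|\beta|=2j$ and $|\beta|\geq j$.

Consequently, for $j\geq1$, the part $\nabla\cdot A\nabla$ of $P^*$ contributes terms
\[
M^{-2j}L^{-j}\partial_y^\alpha\big((\partial_y^\beta A)\nabla\zeta\big),\qquad |\alpha|=2j+1-|\beta|\leq2j,\quad |\beta|\geq j.
\]
By Lemma 4.1 the weighted norm of such a term is at most
\[
C(n,j)M^{1-|\beta|}\|\partial_y^\beta A\|_{C^0}\|\omega\nabla\zeta\|.
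\]
The case $|\beta|=1$ occurs only for $j=1$. Since $\|\nabla A\|_{C^0}\leq C(n)\varepsilon_0$, these terms total at most $C(n)\varepsilon_0m\|\omega\nabla\zeta\|$. For $|\beta|\geq2$ the factor multiplying $\|\omega\nabla\zeta\|$ is $O(M^{-1})$, by (\ref{H2}).

In the same way, the terms containing $b$ and $c$ contribute $C(n)\varepsilon_0\|\omega|\zeta|_1\|$ when $j=0$, and $O(M^{-1})\|\omega|\zeta|_1\|$ when $j\geq1$. Hence for large $N$,
\[
\|\omega\mathcal{E}\zeta\|\leq(C_2\varepsilon_0m+1)\big\|\omega|\zeta|_1\big\|.
\]
By (\ref{p}) this error is absorbed in (\ref{carl2}). Finally $\omega$ is bounded above independently of $N$, and $\||\zeta|_1\|\leq CM\|L\zeta\|$. Q.E.D.\medskip

The third lemma solves the equation near the edge, where $\omega$ is too small for (\ref{dual}) to be useful. Write $P=\partial_t^2+Y$, so that $Y$ differentiates only in $y$. If $J$ is any right inverse of $\partial_t^2$, then a telescoping sum gives
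\begin{equation}\label{tel}
P\sum_{i=0}^{l-1}(-JY)^iJg=g-(-YJ)^lg.
\end{equation}
We say that $g=O_*(\tau)$ on a set if $|D^jg|\leq C\tau N^j$ there for every $j\geq0$. The constant may depend on $j$, $r$, and $\{B_i\}$, but not on $N$.\medskip

\textbf{Lemma 4.3.} \textit{Let $\kappa=2$, and let $\varphi$ be as in Theorem 4.1. Then $\varphi=Pw_1+\varphi_1+e_1$, where}
\[
w_1=O_*(1),\qquad \varphi_1=O_*(N),\qquad e_1=O_*(N^{-2r})
\]
\textit{on $\Omega$, and $\varphi_1$ vanishes on $\{\rho\leq\delta_1\}$.}\medskip

\textit{Proof.} Let $V=\{|s|\leq2\sqrt{\delta_1},\ |\mu|\leq2/N\}$. By (\ref{H2}) and implicit differentiation, the derivatives of order $j\geq1$ of $k$, $t_0$, and $\mu$ are $O(N^{j-1})$. Together with (\ref{k}), this shows that $k$ and $\mu$ are $O_*(N^{-1})$ on $V$, and that $s=O_*(\sqrt{\delta_1})$ there. Thus $Y$ maps $O_*(\tau)$ to $O_*(N\tau)$ on $V$. The right inverse
\[
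Jg(t,y)=s^2\int_0^1(1-\xi)\,g(t_0(y)+\xi s,y)\,d\xi
\]
of $\partial_t^2$ maps $O_*(\tau)$ to $O_*(\delta_1\tau)$ on $V$. So each application of $YJ$ gains a factor $N^{-0.02}$.

Let $W$ be the sum in (\ref{tel}) with $g=\varphi$ and $l=100r$. Then $W=O_*(\delta_1)$ on $V$. Let $\chi=\chi_0(s/\sqrt{\delta_1})\chi_0(N\mu)$, where $\chi_0\in C_c^\infty(-2,2)$ equals $1$ near $[-1,1]$. Then $\chi=O_*(1)$, and $\chi=1$ near $\{\rho\leq\delta_1\}$. The functions
\[
w_1=\chi W,\qquad \varphi_1=(1-\chi)\varphi-[P,\chi]W,\qquad e_1=\chi(-YJ)^l\varphi
\]
have the required properties. Q.E.D.\medskip

\textit{Proof of Theorem 4.1.} Take $m=2r$ and define $p$ by (\ref{p}). As $C_1$ and $C_2$ depend only on $n$, we can fix $\varepsilon_0$ and $r_0\geq2$ so that
\begin{equation}\label{loss}
1.02\,p+2\leq r/1000\qquad\text{for all }r\geq r_0.
\end{equation}
Then choose $p_1\geq p$ with $0.03\,p_1\geq4r+4$. In the rest of the proof, constants may depend on $r$ and $\{B_j\}$ but not on $N$.

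If $\kappa=2$ we decompose $\varphi$ by Lemma 4.3. If $\kappa=1$ we put $\varphi_1=\varphi$ and $w_1=e_1=0$. Let $F=N\delta_1^{-p}$. When $\kappa=2$, the function $L^m\varphi_1$ is supported where $\omega\geq\delta_1^p$, because $L^m$ is a differential operator. So in both cases $\|\omega^{-1}L^m\varphi_1\|\leq CF$. By (\ref{dual}),
\[
|(\varphi_1,\sigma)|=|(L^m\varphi_1,L^{-m}\sigma)|\leq CF\big(\|L^{-m}P^*\sigma\|+\eta M\|L^{1-m}\sigma\|\big)
\]
for all $\sigma\in C_c^\infty(\Omega)$. The Hahn-Banach theorem now provides $w_2$ and $e$ with $Pw_2=\varphi_1-e$ in the sense of distributions, and
\[
\|L^mw_2\|\leq CF,\qquad \|L^{m-1}e\|\leq C\eta MF\leq CNM\delta_0^{-1}(\delta_0/\delta_1)^{p_1}\leq CN^{-4r}.
\]

It remains to obtain regularity in $t$. Let
\[
\|g\|_{j,l}=\sum_{i\leq j,\ |\alpha|\leq l}M^{-i-|\alpha|}\|\partial_t^i\partial_y^\alpha g\|,
\]
and let $J_0$ denote twofold integration in $t$ from $t=0$. Then
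\[
\|Yg\|_{j,l}\leq CM^2\|g\|_{j,l+2},\qquad \|J_0g\|_{j+2,l}\leq C\|g\|_{j,l}.
\]
We know that $\|w_2\|_{0,4r}\leq CF$ and $\|e\|_{0,4r-2}\leq CN^{-4r}$. Put
\[
w_3=w_2+\sum_{i=0}^{r-1}(-J_0Y)^iJ_0e,\qquad e_2=(-YJ_0)^re.
\]
Then
\[
\|w_3\|_{0,2r}\leq CF,\qquad \|e_2\|_{2r,2r-2}\leq CM^{2r}N^{-4r}=CN^{-1.8r},
\]
and (\ref{tel}) gives
\begin{equation}\label{w3}
\partial_t^2w_3=\varphi_1-e_2-Yw_3.
\end{equation}

We claim that
\[
\|\partial_t^i\partial_y^\alpha w_3\|\leq CFM^{i+|\alpha|},\qquad i+|\alpha|\leq r.
\]
This is known for $i=0$, and it follows from (\ref{w3}) for $i=2$. For $i=1$, apply the inequality $\|g'\|\leq C(\Lambda\|g\|+\Lambda^{-1}\|g''\|)$ on $(-1,1)$ to the Fourier coefficient of frequency $\xi$ in $y$, with $\Lambda=M+|\xi|$. For $i\geq3$, differentiate (\ref{w3}) and use induction.

Now let $w=w_1+w_3$. Then $Pw-\varphi=-e_1-e_2$ has norm at most $CN^{-1.8r}$, and $\|w\|_{H^j}\leq CN^{1.02p+1}M^j$ for $j\leq r$. In view of (\ref{loss}), the theorem follows when $N$ is large. Q.E.D.

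\head{5}{The Nash-Moser Iteration}

Let $\varepsilon_0$ be given by Theorem 4.1, and $\varepsilon_1$ by Lemma 2.2. Applying Stein's extension operator [16], followed by a smooth Fourier cut-off at frequency $N$, we obtain smoothing operators $S_N$ on $\Omega$ with
\begin{equation}\label{sm}
\|S_Nw\|_{C^j}\leq c_jN^{j+n}\|w\|,\qquad \|w-S_Nw\|_{H^2}\leq c_r'N^{2-r}\|w\|_{H^r}\quad(r\geq2).
\end{equation}
We fix the constants in (\ref{adm}) once and for all by setting $A_j=\|v_0\|_{C^j}+c_j$.

One step of the iteration raises the frequency from $N$ to $N'=N^{1.2}$, and improves by one the exponent which measures the error.\medskip

\textbf{Proposition 5.1.} \textit{There is an integer $\ell_0\geq22$ such that for each integer $\ell\geq\ell_0$ there exists $N_*(\ell)$, independent of $\varepsilon\in(0,\varepsilon_1]$, with the following property. If $N\geq N_*(\ell)$, $v$ satisfies (\ref{adm}), and $\|\Phi(v)\|\leq N^{-\ell}$, then there is $u\in C^\infty(\overline\Omega)$ such that}
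\[
\|u\|_{C^j}\leq c_j(N')^{j-\ell/2}\quad(j\geq0),\qquad \|\Phi(v+u)\|\leq(N')^{-\ell-1}.
\]

\textit{Proof.} Constants in this proof may depend on $\ell$ but not on $N$, $\varepsilon$, or $v$. Write $\Phi'(v)=EPE^{-1}$ as in Lemma 2.2. That lemma gives $\|\Phi(v)\|_{H^i}\leq CN^i$ for all $i$. Take $i=\ell(j+n)$, interpolate with the $L^2$ bound, and apply the Sobolev lemma. We obtain
\[
\|\Phi(v)\|_{C^j}\leq C\|\Phi(v)\|^{1-1/\ell}\|\Phi(v)\|_{H^i}^{1/\ell}\leq CN^{j+n+1-\ell}.
\]

Thus Theorem 4.1 applies to $\varphi=-N^{\ell-n-1}E^{-1}\Phi(v)$, with $r=10\ell$. Multiply the resulting solution by $N^{n+1-\ell}E$ and call the product $w$. If $\ell_0$ is large in terms of $n$, and $N$ is large in terms of $\ell$, then
\[
\|\Phi'(v)w+\Phi(v)\|\leq N^{-2\ell},\qquad \|w\|_{H^j}\leq N^{-0.98\ell}M^j\quad(0\leq j\leq r).
\]

Set $u=S_{N'}w$. Since $M/N'=N^{-0.1}$, (\ref{sm}) gives
\[
\|u\|_{C^j}\leq c_j(N')^{j+n}N^{-0.98\ell},\qquad \|u-w\|_{H^2}\leq C(N')^2N^{-1.98\ell}.
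\]
The first of these implies the asserted bound for $u$ if $\ell_0$ is large. By Taylor's formula,
\[
\|\Phi(v+u)\|\leq\|\Phi(v)+\Phi'(v)w\|+C\|u-w\|_{H^2}+C\|u\|_{C^2}^2\leq C(N')^{2n+4}N^{-1.96\ell}.
\]
As $N^{-1.96\ell}\leq(N')^{-1.6\ell}$, the right side is at most $(N')^{-\ell-1}$ for large $\ell_0$ and $N$. Q.E.D.\bigskip

\textsc{Proof of Theorem 1.1}\bigskip

Choose $N_0\geq N_*(\ell_0)$ so large that the sequence $N_{i+1}=N_i^{1.2}$ satisfies
\begin{equation}\label{N0}
\sum_{i\geq0}N_i^{-1}\leq\min(1,\varepsilon_1/c_{10}).
\end{equation}
Since $\Phi(v_0)=\varepsilon h$, we may then fix $\varepsilon\in(0,\varepsilon_1]$ so small that $\|\Phi(v_0)\|\leq N_0^{-\ell_0}$.

Suppose that $v_i$ and $\ell_i\geq\ell_0$ have been found, that $v_i$ satisfies (\ref{adm}) with $N=N_i$, and that
\begin{equation}\label{ind}
N_i\geq N_*(\ell_i),\qquad \|\Phi(v_i)\|\leq N_i^{-\ell_i}.
\end{equation}
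Let $u_i$ be given by Proposition 5.1, and set $v_{i+1}=v_i+u_i$. Put $\ell_{i+1}=\ell_i+1$ if $N_{i+1}\geq N_*(\ell_i+1)$, and $\ell_{i+1}=\ell_i$ otherwise. In either case (\ref{ind}) holds for $i+1$. Because $\ell_0\geq22$, we have for $j\geq10$
\[
\|v_{i+1}-v_0\|_{C^j}\leq c_j\sum_{l=1}^{i+1}N_l^{j-11}\leq c_jN_{i+1}^{j-10}\sum_{l\geq0}N_l^{-1}.
\]
By (\ref{N0}), $v_{i+1}$ satisfies (\ref{adm}) with $N=N_{i+1}$. So the construction continues indefinitely.

Since $N_i\to\infty$, the rule for choosing $\ell_{i+1}$ forces $\ell_i\to\infty$. The bound $\|u_i\|_{C^j}\leq c_jN_{i+1}^{j-\ell_i/2}$ then shows that $\sum u_i$ converges in $C^j(\overline\Omega)$ for every $j$. The limit $v$ of the $v_i$ is smooth, $\Phi(v)=0$, and $\|v-v_0\|_{C^2}\leq\varepsilon_1$. As $\varepsilon_1$ may be taken as small as we please, Lemma 2.1 completes the proof. Q.E.D.\bigskip

\textsc{Proof of Corollary 1.1}\bigskip

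Translate the given point to the origin, and take $f=(1+|Du|^2)^{(n+2)/2}$. If $K(0)\neq0$, then (\ref{ma}) can be solved classically, as an elliptic or strictly hyperbolic equation. If $K(0)=0$, then Theorem 1.1 covers every case but one: $n$ is even, $DK(0)=0$, and $D^2K(0)$ is positive definite. In that case $K\geq0$ near the origin and has an isolated zero of order two there, so the theorem of Hong and Zuily quoted in $\S1$ applies. Q.E.D.

\begin{center}
\textbf{References}
\end{center}

\noindent[1] T. Chen, \textit{Smooth local solutions to degenerate hyperbolic Monge-Amp\`ere equations}, Ann. PDE, \textbf{5} (2019), Paper No. 1.\medskip

\noindent[2] Q. Han, \textit{Local solutions to a class of Monge-Amp\`ere equations of mixed type}, Duke Math. J., \textbf{136} (2007), 421-473.\medskip

\noindent[3] Q. Han, J.-X. Hong, \& C.-S. Lin, \textit{Local isometric embedding of surfaces with nonpositive Gaussian curvature}, J. Differential Geom., \textbf{63} (2003), 475-520.\medskip

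\noindent[4] Q. Han, \& M. Khuri, \textit{Smooth solutions to a class of mixed type Monge-Amp\`ere equations}, Calc. Var. \& P.D.E., \textbf{47} (2013), 825-867.\medskip

\noindent[5] J.-X. Hong, \& C. Zuily, \textit{Existence of $C^\infty$ local solutions for the Monge-Amp\`ere equation}, Invent. Math., \textbf{89} (1987), 645-661.\medskip

\noindent[6] L. H\"ormander, \textit{The Analysis of Linear Partial Differential Operators} IV, Springer-Verlag, Berlin, 1985.\medskip

\noindent[7] M. Khuri, \textit{Local solvability of degenerate Monge-Amp\`ere equations and applications to geometry}, Electron. J. Diff. Eqns., \textbf{2007} (2007), No. 65, 1-37.\medskip

\noindent[8] M. Khuri, \textit{Counterexamples to the local solvability of Monge-Amp\`ere equations in the plane}, Comm. PDE, \textbf{32} (2007), 665-674.\medskip

\noindent[9] C.-S. Lin, \textit{The local isometric embedding in $\mathbb{R}^3$ of 2-dimensional Riemannian manifolds with nonnegative curvature}, J. Differential Geom., \textbf{21} (1985), 213-230.\medskip

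\noindent[10] C.-S. Lin, \textit{The local isometric embedding in $\mathbb{R}^3$ of two-dimensional Riemannian manifolds with Gaussian curvature changing sign cleanly}, Comm. Pure Appl. Math., \textbf{39} (1986), 867-887.\medskip

\noindent[11] S. {\L}ojasiewicz, Jr., \& E. Zehnder, \textit{An inverse function theorem in Fr\'echet-spaces}, J. Funct. Anal., \textbf{33} (1979), 165-174.\medskip

\noindent[12] Y. Luo, \& Q. Wang, \textit{A smooth metric without local $C^2$ isometric immersions in $\mathbb{R}^3$}, preprint, arXiv:2612.41924.\medskip

\noindent[13] O. Oleinik, \textit{On the Cauchy problem for weakly hyperbolic equations}, Comm. Pure Appl. Math., \textbf{23} (1970), 569-586.\medskip

\noindent[14] OpenAI, \textit{A smooth metric with no local isometric immersion into three-space}, preprint, 2026.\medskip

\noindent[15] C. Rios, E. Sawyer, \& R. Wheeden, \textit{A higher-dimensional partial Legendre transform, and regularity of degenerate Monge-Amp\`ere equations}, Adv. Math., \textbf{193} (2005), 373-415.\medskip

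\noindent[16] E. Stein, \textit{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, Princeton, 1970.

\end{document}
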